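\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{Proposition}{Proposition}

\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}[1]{\lfloor #1\rceil}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}

\title[Small doubling in ordered groups]
{Small doubling in ordered groups:\\ a polynomial structure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\ge 2$. We prove that a finite subset $S$ of an ordered group with
$|S^2|\le K|S|$ is covered by $K^C$ cosets of a nilpotent subgroup of Hirsch
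length at most $C\log K$, where $C$ is an absolute constant. Both bounds are
optimal up to the value of $C$. Thus the polynomial form of the
Breuillard--Green--Tao covering theorem, which fails in general, holds in all
ordered groups.
\end{abstract}

\maketitle

\section{Introduction}

For a finite non-empty subset $S$ of a group, write
$S^2=\{xy\mid x,y\in S\}$. The inverse problem of small doubling asks for the
algebraic reason behind an inequality
\begin{equation}\label{doubling}
|S^2|\le K|S|.
\end{equation}
In the integers it is answered by Freiman's theorem \cite{F}. For arbitrary
groups, Breuillard, Green and Tao \cite{BGT}, building on work of Hrushovski
\cite{Hr}, confirmed a conjecture of Helfgott and Lindenstrauss: $S$ is covered
by cosets of a finite-by-nilpotent subgroup, and the number of cosets is bounded
in terms of $K$. Their proof gives no explicit bound. A quasipolynomial bound
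$\exp((\log K)^{O(1)})$ was recently obtained by Gupta \cite{Gu}, and announced
independently by Jing and Tran \cite{JT}.

One would like a bound polynomial in $K$, since only such a bound says something
when $K$ is a small power of $|S|$. In general this is impossible, as shown by
Breuillard and Tointon \cite{BT} and by Eberhard \cite{Eb}: as many as
$K^{c\log\log K}$ cosets may be needed (see also \cite{Gu}). Polynomial bounds
are known in particular settings. Among these are free groups \cite{Ra} and
complex linear groups, with an exponent depending on the dimension
\cite{BGTlin}. In torsion-free abelian groups, Gowers, Green, Manners and Tao
\cite{GGMT1} proved that $S$ is covered by $K^{O(1)}$ cosets of a subgroup of
rank $O(\log K)$. This is the weak polynomial Freiman--Ruzsa theorem.

A group is \emph{ordered} if it is equipped with a total order invariant under
multiplication on both sides, and \emph{orderable} if it admits such an order.
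Examples are torsion-free nilpotent groups, free groups, free soluble groups,
pure braid groups and Thompson's group $F$. The study of \eqref{doubling} in
ordered groups was begun by Freiman, Herzog, Longobardi and Maj \cite{FHLM}, who
showed that $\langle S\rangle$ is abelian if $|S^2|\le 3|S|-3$. With Plagne and
Stanchescu \cite{FHLMPS}, they bounded the number of generators of
$\langle S\rangle$ in terms of $|S^2|-3|S|$, and proved that $\langle S\rangle$
is metabelian if $|S|$ is large compared with this difference. They also showed
that $\langle S\rangle$ need not be soluble when $|S^2|=4|S|-5$. For larger $K$
one must therefore split $S$ into pieces, and the question is how many.

Apart from the general theorems above, explicit answers were known for
residually nilpotent groups \cite{BGTdim,To}, with bounds that are not
polynomial. Here we obtain a polynomial bound for every $K$ and every ordered
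group.

\section{Main results and outline of the paper}

Our main result is the following.

\begin{Thm}\label{main}
There is an absolute constant $C$ with the following property. Let $K\ge2$ and
let $S$ be a finite non-empty subset of an orderable group such that
$|S^2|\le K|S|$. Then $S$ is covered by at most $K^C$ left cosets of a finitely
generated nilpotent subgroup of Hirsch length at most $C\log K$.
\end{Thm}

The class of this subgroup, and the number of generators of each of its
subgroups, are then also at most $C\log K$. The constant $C$ is effective but
very large. Examples in Section \ref{secfinal} show that neither bound can be
improved, except for the value of $C$. For abelian groups, Theorem \ref{main}
is the theorem of \cite{GGMT1} quoted above.

We record three immediate consequences. The first is a product theorem.

\begin{cor}
Let $S$ be a finite non-empty subset of an orderable group and let $\delta>0$.
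Then either $|S^2|>|S|^{1+\delta}$, or some coset of a nilpotent subgroup
contains at least $2^{-C}|S|^{1-C\delta}$ elements of $S$.
\end{cor}

The second is a counterpart, for arbitrary $K$, of the results on generators in
\cite{FHLMPS}.

\begin{cor}
A set $S$ as in Theorem \ref{main} is a union of at most $K^C$ subsets, each of
which generates a subgroup with at most $1+C\log K$ generators.
\end{cor}

The group $\mathrm{PL}_+[0,1]$ of increasing piecewise linear homeomorphisms of
the interval is orderable, and its nilpotent subgroups are abelian \cite{FF}.
This gives the third.

\begin{cor}
If $K\ge2$, then a finite subset of $\mathrm{PL}_+[0,1]$, and in particular of
Thompson's group $F$, which satisfies \eqref{doubling} is covered by $K^C$
cosets of a free abelian subgroup of rank at most $C\log K$.
\end{cor}

A \emph{$K$-approximate group} is a finite symmetric set $A$ containing $1$ such
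that $A^2$ is covered by $K$ left translates of $A$. Theorem \ref{main} will be
deduced from its version for such sets.

\begin{Thm}\label{approx}
Let $K\ge2$ and let $A$ be a $K$-approximate group in an orderable group. Then
$A$ is covered by $K^{O(1)}$ left cosets of a nilpotent subgroup of Hirsch
length $O(\log K)$ which is generated by a subset of $A^2$.
\end{Thm}

To describe the proof we need some notation. All implied constants are absolute.
We write $[a,b]=aba^{-1}b^{-1}$, we denote the lower central series of $G$ by
$\gamma_i(G)$, and we put $G'=\gamma_2(G)$ and $G_\QQ=(G/G')\otimes\QQ$.
Throughout,
$$
p=101,\qquad \Phi(G)=G^pG'.
$$
For a finitely generated subgroup $W$ of $G$, let
$$
r_G(W)=\log|W\Phi(G):\Phi(G)|+\dim(\text{span of $W$ in $G_\QQ$}).
$$
Note that $r_N(W)\ge r_G(W)$ if $W\le N\le G$.

All random variables take finitely many values. We write $\HH$ for Shannon
entropy and $\II$ for mutual information, with natural logarithms. We also use
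entropy at unit resolution in $\RR$ and in hyperbolic space $\mathbb H^3$. Fix a
maximal $1$-separated set in each (in $\RR$ take $\ZZ$), let $\rd{\omega}$ be a
point of this set nearest to $\omega$, and put $\HH^*(\omega)=\HH(\rd\omega)$
for a random point $\omega$. If $\omega$ and $\omega'$ are always at distance
$O(1)$, then $\HH(\rd\omega\mid\rd{\omega'})=O(1)$.

Let $\mu$ be a symmetric probability measure on a group $G$, whose support is
finite and generates $G$. The letters $s,s_0,s_1,\dots$ denote independent
random elements with law $\mu$. A \emph{word} is a product of at most $1000$
random elements with law $\mu$, \emph{which need not be independent}. For
instance, $s_1^p$ and $[s_1,s_2]$ are words. For $L\le G$, put
$$
c(L)=\HH(sL),
$$
the entropy of the random coset $sL$. We call $\mu$ \emph{$\eps$-saturated} if
it has the four properties below, where $C_0$ is an absolute constant specified
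in Section \ref{secsat}.
\begin{itemize}
\item[(S1)] If $L\le G$ and $w$ is a word independent of $s$, then
$$\HH(wsL)\le(1+\eps)c(L).$$
\item[(S2)] If $G$ acts isometrically on $\RR$ or $\mathbb H^3$, $\omega$ is a
point and $w$ is a word independent of $s$, then
$$\HH^*(ws\omega)\le(1+\eps)\HH^*(s\omega)+C_0.$$
\item[(S3)] If $L$ is a random subgroup of $G$ which always contains $s$, then
$\EE\,c(L)\le2\,\II(s;L)$. Here the function $c$ is evaluated at each value of
$L$.
\item[(S4)] Every $N\le G$ has a finitely generated subgroup $W$ with
$$r_N(W)+5\bigl(c(W)-c(N)\bigr)\le r_G(G)+\eps\,c(N).$$
\end{itemize}
Roughly, (S1) and (S2) say that $\mu$ hardly grows in any action, and (S4) says
that one cannot gain generators by passing to a subgroup. It is essential that
the errors are measured against the entropy of the action in question, which may
be far smaller than $\log K$.

In Section \ref{secsat} we construct saturated measures in an arbitrary group.

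\begin{Thm}\label{exist}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. If
$A$ is a finite non-empty subset of a group $\Gamma$, then there are $a\in A$, a
subgroup $G\le\Gamma$ and an $\eps$-saturated measure on $G$ supported in
$A^{-1}A$, such that
$$
\log\frac{|A|}{|A\cap aG|}\le C_\eps\Bigl(\log\frac{|A^3|}{|A|}+r_G(G)\Bigr).
$$
\end{Thm}

Sections \ref{secgen} to \ref{secaff} study a group $G$ with a saturated
measure. We show that its torsion-free nilpotent quotients have bounded Hirsch
length, that $G'$ is finitely generated, and that $G$ has no non-abelian action
on the line by increasing affine maps. The order is first used in Section
\ref{secord}, where these three facts give the next theorem.

\begin{Thm}\label{rigid}
There is an absolute $\eps>0$ such that every orderable group $G$ with an
$\eps$-saturated measure is nilpotent, of Hirsch length at most
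$\frac52\log_p|G:\Phi(G)|$.
\end{Thm}

Theorems \ref{main} and \ref{approx} are deduced in Section \ref{secfinal}.

Several ideas come from earlier work. Minimizing a penalized entropy functional
is the method of \cite{GGMT1}. The main term of our functional is a
non-commutative form of the multidistance of \cite{GGMT2}, and we use the main
theorem of that paper. The use of $p$-th powers follows the use of dilates by
Green, Manners and Tao \cite{GMT}. Lemma \ref{slice} is a variant of the
comparison between the analytic rank and the slice rank of a trilinear form
\cite{AKZ,CM}. Our use of (S4) is modelled on Thompson's theorem that a finite
$p$-group of odd order which needs more generators than each of its proper
subgroups has class at most $2$ (see \cite{La}). The final passage to convex
subgroups is in the spirit of \cite{LMR}.

\section{Saturated measures: proof of Theorem \ref{exist}}\label{secsat}

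For an $A$-valued random variable $Y$, let $G(Y)$ be the group generated by the
elements $y^{-1}y'$ with $y,y'$ in the support of $Y$. Define
$$
\beta(Y)=\min_T\Bigl(10\,\II(Y;T)+\EE\,r_{G(Y)}(\langle T^{-1}T\rangle)\Bigr),
$$
where $T$ runs over the random subsets of the support of $Y$, coupled with $Y$
so that $Y\in T$. Taking for $T$ the whole support gives
$0\le\beta(Y)\le r_{G(Y)}(G(Y))$.

If $\tau$ is another random variable, let $\beta(Y\mid\tau)$ be the average of
$\beta$ over the conditional laws of $Y$. Choose an optimal $T$ for each value
of $\tau$. Since $\II(Y;T)\le\II(Y;\tau)+\II(Y;T\mid\tau)$, and since enlarging
$G$ does not increase $r_G(W)$, we get
\begin{equation}\label{lip}
\beta(Y)\le10\,\II(Y;\tau)+\beta(Y\mid\tau).
\end{equation}
The function $\beta$ is upper semicontinuous in the law of $Y$. Indeed, the
support of a nearby law contains that of $Y$. We may keep the conditional law of
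$T$ at the old points, and take $T=\{y\}$ at each new point $y$.

Let $\theta>0$ be small in terms of $\eps$. By semicontinuity, there are
independent $A$-valued random variables $X,Y,Z$ which minimize
$$
\HH(XYZ)-\bigl(\tfrac13+\theta^2\bigr)\bigl(\HH(X)+\HH(Y)+\HH(Z)\bigr)
-\theta\beta(Y).
$$
Put $G=G(Y)$, and let $\mu$ be the law of $Y'^{-1}Y$, where $Y'$ is an
independent copy of $Y$. The entropy $\HH(XYZ)$ is at least each of
$\HH(X),\HH(Y),\HH(Z)$. So comparison with three uniform variables gives
$$
\theta^2\bigl(\log|A|-\HH(Y)\bigr)\le\log(|A^3|/|A|)+\theta\,r_G(G).
$$
As $Y$ is supported in a set $A\cap aG$, this is the required inequality. It
remains to prove that $\mu$ is $\eps$-saturated.

Suppose that $X,Y,Z$ are conditionally independent given $\tau$, and put
$J=\II(X,Y,Z;\tau)$. Each conditioned triple competes in the minimization, so
\begin{equation}\label{minimal}
\II(XYZ;\tau)+\theta\bigl(\beta(Y\mid\tau)-\beta(Y)\bigr)
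\le\bigl(\tfrac13+\theta^2\bigr)J.
\end{equation}
By \eqref{lip}, it follows that
\begin{equation}\label{third}
\II(XYZ;\tau)\le\bigl(\tfrac13+11\theta\bigr)J.
\end{equation}

We treat two kinds of $\Gamma$-space together. The first is an arbitrary
$\Gamma$-set; here we put $\kappa=0$, $\rd\omega=\omega$ and $\HH^*=\HH$. The
second is the space induced from an isometric action of $G$ on $\RR$ or
$\mathbb H^3$. It is a disjoint union of copies of that space, with rounding
defined in each copy; here we put $\kappa=1$.

\begin{Lemma}\label{chain}
Let $t$ be a random variable such that $(Y,t)$, $X$, $Z$ are independent, and
let $\omega$ be a point determined by $t$. Put
$$
\omega'=\rd{Y\omega},\qquad\alpha=\rd{Z^{-1}\omega},\qquad
\zeta=\rd{X\omega'},\qquad\tau=(t,\omega',\alpha,\zeta),
$$
$$
x=\HH(\zeta\mid\omega'),\quad y=\HH(\omega'\mid t),\quad
z=\HH(\alpha\mid t),\quad m=\min(x,y,z).
$$
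Then the five numbers $x,y,z,\HH(\alpha\mid\zeta),\HH(\zeta\mid\alpha)$ lie
between $m-O(\kappa)$ and $\II(XYZ;\tau)+O(\kappa)$, and
$$
\II(XYZ;\tau)\le(1+O(\theta))\bigl(m+\II(Y;t)\bigr)+O(\kappa).
$$
The same holds with $(Z^{-1},Y^{-1},X^{-1})$ in place of $(X,Y,Z)$.
\end{Lemma}

\begin{proof}
Fixing $\tau$ imposes separate conditions on $X$, on $(Y,t)$ and on $Z$. Hence
\eqref{third} applies, and the chain rule gives $J=\II(Y;t)+x+y+z$. Put
$M=\II(XYZ;\tau)$. The points $XYZ\alpha$ and $\zeta$ are equal if $\kappa=0$
and at bounded distance if $\kappa=1$, so
$$
M\ge\II(XYZ;\zeta\mid\alpha)\ge\HH(\zeta\mid\alpha)-O(\kappa).
$$
In the same way, $M\ge\HH(\alpha\mid\zeta)-O(\kappa)$. Since $\alpha$ and
$\zeta$ are independent given $t$, we also have
$$
\HH(\alpha\mid\zeta)\ge z,\qquad
\HH(\zeta\mid\alpha)\ge\HH(\zeta\mid t)\ge\max(x,\,y-O(\kappa)).
$$
For the last inequality, condition further on $\omega'$ or on $X$. This proves
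the first assertion. Now \eqref{third} gives
$$
M\le\bigl(\tfrac13+11\theta\bigr)\bigl(\II(Y;t)+m+2M+O(\kappa)\bigr),
$$
which is the second. We have only used \eqref{third}, which holds equally for
the triple $(Z^{-1},Y^{-1},X^{-1})$.
\end{proof}

\begin{proof}[Proof of (S1) and (S2)]
On a larger probability space, we can write
$$
ws=Y_l^{-1}Y_{l-1}\cdots Y_1^{-1}Y_0,\qquad l\le2001,
$$
where each $Y_j$ has the law of $Y$, and $Y_0$, $(Y_1,\dots,Y_l)$, $X$, $Z$ are
independent. Fix a point $\omega$. Put $\omega_0=\rd{Y_0\omega}$ and
$\omega_j=\rd{Y_j^{(-1)^j}\omega_{j-1}}$. Let $\zeta_j=\rd{X\omega_j}$ for even
$j$, and $\zeta_j=\rd{Z^{-1}\omega_j}$ for odd $j$. Put $h=\HH(\omega_0)$, and
write $\simeq$ for equality up to $O(\theta h+\kappa)$. We claim that
\begin{equation}\label{induct}
\HH(\zeta_j)\simeq\HH(\zeta_j\mid\omega_j)\simeq h\qquad(0\le j\le l).
\end{equation}

For $j=0$ this is Lemma \ref{chain} with $t$ constant, in which case $\alpha$
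and $\zeta$ are independent. Suppose that \eqref{induct} holds for $j$. We have
\begin{equation}\label{sandwich}
h-O(\kappa)\le\HH(\omega_j\mid Y_1,\dots,Y_l)\le\HH(\omega_j)
\le\HH(\zeta_j)+O(\kappa).
\end{equation}
If $j<l$, it follows that $\II(Y_{j+1};\omega_j)\simeq0$. Apply Lemma
\ref{chain} to $Y_{j+1}$, with $\omega_j$ as both the variable $t$ and the
point, using the inverted triple if $j$ is even. Then $\alpha=\zeta_j$,
$\zeta=\zeta_{j+1}$ and $z\simeq h$, so all five numbers are $\simeq h$. One of
them is $\HH(\zeta_{j+1}\mid\omega_{j+1})$, and
$$
\HH(\zeta_{j+1})=\HH(\zeta_j)+\HH(\zeta_{j+1}\mid\zeta_j)
-\HH(\zeta_j\mid\zeta_{j+1})\simeq h.
$$
This proves \eqref{induct}. The constants stay absolute because $l$ is bounded.

By \eqref{sandwich} we obtain $\HH^*(ws\omega)\simeq h$. For the empty word this
reads $\HH^*(s\omega)\simeq h$. The space $\Gamma/L$ now gives (S1), and the
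induced spaces give (S2), with a constant $C_0$ independent of $\theta$.
\end{proof}

\begin{proof}[Proof of (S3) and (S4)]
By the preceding proof and Lemma \ref{chain} with $t$ constant, each $L\le G$
satisfies
$$
\HH(YL)\le c(L)\le(1+O(\theta))\HH(Z^{-1}L).
$$
Suppose that $t$ determines a subgroup $L\le G$ together with the coset $YL$.
Apply Lemma \ref{chain} to the point $L$ in the disjoint union of the relevant
spaces $\Gamma/L$. Then $y=0$, and the bound for $z$ gives
\begin{equation}\label{spread}
\EE\,c(L)\le(1+O(\theta))\II(Y;t).
\end{equation}

For (S3), write $s=Y'^{-1}Y$, with $L$ independent of $(Y,Y')$ given $s$, and
take $t=(L,Y')$. Then $YL=Y'L$ and
$\II(Y;t)=\II(Y;L\mid Y')\le\II(s;L)$, so \eqref{spread} applies.

For (S4), take $t$ constant and $\omega=N\in\Gamma/N$ in Lemma \ref{chain}.
Then $J=x+y+z\le4c(N)$ and $\II(XYZ;\tau)\ge J/3$. The law of $Y$ given $\tau$
is its law given $YN$. Hence \eqref{minimal} yields
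$$
\beta(Y\mid YN)\le r_G(G)+4\theta c(N).
$$
Choose an optimal $T$ for each value of $YN$, and put
$W=\langle T^{-1}T\rangle$. The group associated with each conditional law lies
in $N$, so $W\le N$ and
$$
\EE\,r_N(W)+10\,\II(Y;T\mid YN)\le r_G(G)+4\theta c(N).
$$
Now $T$ determines $W$, $YW$ and $YN$. Therefore, by \eqref{spread},
$$
\II(Y;T\mid YN)=\II(Y;T)-\HH(YN)
\ge\tfrac12\EE\bigl(c(W)-c(N)\bigr)-O(\theta)c(N).
$$
So some value of $W$ satisfies (S4). Theorem \ref{exist} is proved.
\end{proof}

\section{The structure of $G$: counting generators}\label{secgen}

In Sections \ref{secgen} to \ref{secord}, $G$ is a group with an
$\eps$-saturated measure $\mu$, where $\eps$ is smaller than a suitable absolute
constant. We put $\Phi=\Phi(G)$, $V=G/\Phi$ and $q=1/100$.

For independent random elements $X,Y$ of a vector space over $\FF_p$, let
$d[X;Y]=\HH(X-Y)-\frac12\HH(X)-\frac12\HH(Y)$. The entropic polynomial
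Freiman--Ruzsa theorem \cite[Theorem 1.3]{GGMT2} states that there is a finite
subspace whose uniform random element $U$ satisfies $d[X;U]\le C_1d[X;Y]$. The
constant $C_1$ is absolute, since $p$ is fixed.

\begin{Lemma}\label{basic}
The following statements hold.
\begin{itemize}
\item[(i)] If $L$ is a proper subgroup of $G$, then $\mu(L)\le1-q$.
\item[(ii)] If $\Phi\le L\le G$, then $\log|G:L|\le(1+O(\eps))c(L)$.
\item[(iii)] If $\Phi\le L\le G$, and $G/N$ is an abelian quotient with no
element of order $p$, then $c(N)+c(L)\le(1+\eps)c(N\cap L)$.
\item[(iv)] If $G/N\cong\ZZ^k$, then $k\le\eps\,c(N)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Suppose that $0<\delta=1-\mu(L)<q$. Let $\eta$ be the binary entropy
function and put $h=\HH(sL\mid s\notin L)$, so that
$c(L)=\eta(\delta)+\delta h$. The probability $\delta'$ that $s_1s_2\notin L$
lies between $2\delta(1-\delta)$ and $2\delta$. Considering the events that
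exactly one of $s_1,s_2$ is in $L$, we find
$$
\HH(s_1s_2L)\ge\eta(\delta')+2\delta(1-\delta)h\ge\tfrac32c(L),
$$
contrary to (S1).

(ii) We prove by induction on $|G:L|$ that $\log|G:L|\le(1+6C_1\eps)c(L)$. We
may assume that $L\ne G$, so $c(L)>0$. Let $\bar s$ be the image of $s$ in
$G/L$. By (S1) and the theorem just quoted, there is a subgroup $L_1\ge L$ such
that the uniform element $U$ of $L_1/L$ satisfies
$$
d[\bar s;U]=c(L_1)+\tfrac12\log|L_1:L|-\tfrac12c(L)\le C_1\eps\,c(L).
$$
Thus $\log|L_1:L|\le(1+2C_1\eps)c(L)$. As $c(L)\le c(L_1)+\log|L_1:L|$, we also
get $c(L_1)\le2C_1\eps\,c(L)$. In particular $L_1\ne L$, and by induction
$\log|G:L_1|\le2c(L_1)\le4C_1\eps\,c(L)$.

(iii) The coset $s_1^ps(N\cap L)$ determines $sL$. Given $s$, it also determines
$s_1^pN$, and hence $s_1N$. So its entropy is at least $c(L)+c(N)$, and (S1)
applies.

(iv) Take $L=N\Phi$ in (iii), and use (ii).
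\end{proof}

The next lemma is the only place where (S4) is used.

\begin{Lemma}\label{gain}
Let $G'\le N\le G$, and let $w$ be a word.
\begin{itemize}
\item[(i)] If $\Phi\le N$ and $w$ takes values in $\Phi$, then
$$\HH(w\Phi(N))\le(1+O(\eps))c(N).$$
\item[(ii)] If $G/N$ has no element of order $p$ and $w$ takes values in $G'$,
then $\HH(w\Phi(N))=O(\eps\,c(N))$. Moreover, there is a subspace $U$ of $N_\QQ$
with
$$\dim U+\HH(w\bmod U)=O(\eps\,c(N)).$$
\end{itemize}
\end{Lemma}

\begin{proof}
Take $W$ as in (S4), and put $h=c(N)$ and $h'=c(W)-h\ge0$. Let $a$ be the
logarithm of the order of the kernel of $W\Phi(N)/\Phi(N)\to G/\Phi$. Let $U$ be
the kernel of the map from the span of $W$ in $N_\QQ$ to $G_\QQ$. Then
$r_N(W)=r_G(W)+a+\dim U$. By Lemma \ref{basic}(iv), the span of $W$ in $G_\QQ$
has codimension at most $\eps\,c(W)$. So (S4) gives
$$
a+\dim U+5h'\le\log|G:W\Phi|+2\eps(h+h').
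$$

Put $h_0=h$ in case (i) and $h_0=0$ in case (ii). Then
$c(W\Phi)\le h_0+h'+\eps(h+h')$. In case (i) this is clear, and in case (ii) it
follows from Lemma \ref{basic}(iii), since $W\le N\cap W\Phi$. By Lemma
\ref{basic}(ii), we conclude that
\begin{equation}\label{budget}
a+\dim U+3h'\le h_0+O(\eps h).
\end{equation}

As $w\in N$, the coset $wsW$ determines $sN$. Hence
$\HH(wsW)\ge h+\HH(wsW\mid s)$. By (S1), some conjugate $W_1=gWg^{-1}$ satisfies
$\HH(wW_1)\le2h'+\eps h$. The values of $w$ in one coset of $W_1$ lie in one
coset of $W_1\cap\Phi$, and therefore in at most $e^a$ cosets of $\Phi(N)$. In
case (ii) they lie in one coset of $W_1\cap G'$, so they are also congruent
modulo the conjugate of $U$ by $g$. All the assertions now follow from
\eqref{budget}.
\end{proof}

For a bilinear map $f$, we write $f(V_1,V_2)$ for the span of its values on
$V_1\times V_2$. Elements of $G$ are identified with their images in $V$.

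\begin{Lemma}\label{slice}
Let $f$ be an alternating bilinear map from $V\times V$ to a vector space over
$\FF_p$, and let $\rho=\EE\rk f(s,\cdot)$. Then there is a subspace $V_0\le V$
with $\codim V_0\le8\rho$ and $\dim f(V_0,V_0)\le8\rho$.
\end{Lemma}

\begin{proof}
Given $s$, choose $t$ uniformly in $\ker f(s,\cdot)$. Then
$\II(s;t)\le\rho\log p$ and $s\in\ker f(t,\cdot)$. By (S3) and Lemma
\ref{basic}(ii), we have $\EE\rk f(t,\cdot)\le3\rho$. Fixing a suitable value of
$s$, we get a subspace $V_1$ with $\codim V_1+\rho_1\le4\rho$, where $\rho_1$ is
the average rank of the maps $f(v,\cdot)$, $v\in V_1$.

We claim that if a vector space of linear maps between finite vector spaces has
average rank $\rho_1$, then all its members send one subspace of codimension at
most $2\rho_1$ into one subspace of dimension at most $2\rho_1$. Intersecting
the former subspace with $V_1$ then proves the lemma.

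We prove the claim by induction on the dimension of the domain, and may assume
that $\rho_1>0$. Let $P,Q$ be independent uniform members of the space. The
Frobenius rank inequality, with $P\oplus Q$ as the middle factor, gives
$$
\rk(P+Q)\ge\rk P+\rk(Q|_{\ker P})+\rk(Q\bmod\im P)-\rk Q.
$$
Let $\rho_P$ be the average rank of the maps induced from $\ker P$ to the
cokernel of $P$. Since $P+Q$ is uniform, taking expectations gives
$2\,\EE\rho_P\le\rho_1$. Thus $\rk P+2\rho_P$ is at most $2\rho_1$ on average.
It equals $2\rho_1$ for $P=0$, so it is at most $2\rho_1$ for some $P\ne0$. Now
apply induction to the maps induced from $\ker P$ to the cokernel of $P$.
\end{proof}

These lemmas have a purely algebraic consequence.

\begin{Proposition}\label{frattini}
If $\Phi\le N\le G$ and $|G:N|=p^k$, then
$$
|\Phi:\Phi(N)[\Phi,G]|\le p^{3k/2}.
$$
\end{Proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. As $p$ is odd, taking
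$p$-th powers and commutators induces a linear map $\pi$ and an alternating
bilinear map $f$ on $V$, with values in $\Phi/\Phi^p[\Phi,G]$. Their values span
this space. The group $E=\Phi/\Phi(N)[\Phi,G]$ is its quotient by
$\pi(N/\Phi)+f(N/\Phi,N/\Phi)$. From now on we let $\pi$ and $f$ take values in
$E$.

Consider the word and the subspaces
$$
w=s_0^p\prod_{i=1}^{100}[s_i,s_{100+i}],\qquad
E_j=\pi(V)+\sum_{i=1}^jf(s_i,V),
$$
and put $E_{-1}=0$. Given $s_1,\dots,s_{100}$, the image of $w$ in $E$ is a sum
of independent terms $u_j\in E_j$, $0\le j\le100$. We have
$$
\HH(u_0+\dots+u_j)\ge\HH(u_j\bmod E_{j-1})+\HH(u_0+\dots+u_{j-1}),
$$
and the first term on the right is at least $(1-O(\eps))\log|E_j/E_{j-1}|$ by
Lemma \ref{basic}(ii). Since $c(N)\le k\log p$, Lemma \ref{gain}(i) shows that
$\EE\dim E_{100}\le5k/4$.

Hence $\EE\dim(E_{j+1}/E_j)\le k/80$ for some $0\le j<100$. We can therefore fix
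$s_1,\dots,s_j$ so that
$$
\dim E_j+20\rho\le3k/2,\qquad\text{where }\
\rho=\EE\rk\bigl(f(s,\cdot)\bmod E_j\bigr).
$$
Apply Lemma \ref{slice} to $f\bmod E_j$. The resulting subspace $V_0$ has
codimension at most $8\rho<k$. As $\pi(V)\le E_j$, the induction hypothesis
shows that $E/(E_j+f(V_0,V_0))$ has dimension at most $12\rho$. Thus
$\dim E\le\dim E_j+8\rho+12\rho\le3k/2$.
\end{proof}

\section{The structure of $G$: nilpotent quotients}\label{secnil}

\begin{Proposition}\label{nil}
Every torsion-free nilpotent quotient $Q$ of $G$ has Hirsch length at most
$\frac52\dim V$.
\end{Proposition}

\begin{proof}
Let $\mathfrak q$ be the rational Mal'cev Lie algebra of $Q$. We regard $Q$ as a
subgroup of $\mathfrak q$ under the Baker--Campbell--Hausdorff product. Let
$\Lambda$ be the Lie algebra over the local ring $\ZZ_{(p)}$ generated by the
image of the support of $\mu$. It is a free module of rank $\dim\mathfrak q$.
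Denote its lower central series by $\Lambda_n$, and put
$$
\{x,y\}=p^{-1}[x,y],\qquad\Lambda^+=\Lambda+\{\Lambda,\Lambda\}.
$$

We begin with an observation. Suppose that $\Lambda_4\le p\Lambda$, so that
$\Lambda_n\le p^{\lfloor(n-1)/3\rfloor}\Lambda$ for all $n$. By Dynkin's
formula, the denominators in degree $n$ of the Baker--Campbell--Hausdorff series
are prime to $p$ if $n<p$, and always have $p$-adic valuation at most
$n/(p-1)+2\log_pn$. As $p=101$, all terms of degree at least $3$ take values in
$\Lambda_3+p^2\Lambda$. Thus $\Lambda$ is a group containing $Q$. If $I$ is an
ideal with
\begin{equation}\label{ideal}
\Lambda_3+p^2\Lambda\le I\le p\Lambda^+,
\end{equation}
then $\Lambda/I$ is a finite quotient $p$-group, with product
$x+y+\frac12[x,y]$ and Frattini subgroup $p\Lambda^+/I$. The generators of $Q$
span $\Lambda/p\Lambda^+$, so $G$ maps onto $\Lambda/I$.

We now prove, by induction on $\dim\mathfrak q$, that $\Lambda^+$ is closed
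under $\{\,,\}$. Note that this property implies
$\Lambda_3\le p^2\Lambda^+\le p\Lambda$. Let $\mathfrak z$ be a central line in
$\mathfrak q$. By induction, $\Lambda^++\mathfrak z$ is closed under $\{\,,\}$.
Hence $\Lambda_3\le p\Lambda+\mathfrak z$ and $\Lambda_4\le p\Lambda$, so the
observation applies.

Let $\widehat\Lambda$ be the Lie algebra generated by $\Lambda$ under $\{\,,\}$.
It is a finitely generated module, and
$\widehat\Lambda=\Lambda^++(\widehat\Lambda\cap\mathfrak z)$. Suppose that
$\widehat\Lambda\ne\Lambda^+$. Then some non-zero linear map
$\xi\colon\widehat\Lambda\to\FF_p$ vanishes on $\Lambda^+$. Let $R$ be the
radical of the alternating form $\xi(\{x,y\})$ on $\widehat\Lambda$. It contains
$p\widehat\Lambda$ and $\widehat\Lambda\cap\mathfrak z$, and it is closed under
$\{\,,\}$ by the Jacobi identity. Write $|\Lambda:\Lambda\cap R|=p^k$.

If $k=0$, then $R=\widehat\Lambda$, and $\xi$ vanishes on
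$\Lambda+\{\widehat\Lambda,\widehat\Lambda\}=\widehat\Lambda$. So $k\ge1$. In
the symplectic space $\widehat\Lambda/R$, the image of $\Lambda$ is isotropic
and the image of $\Lambda^+$ is everything. Therefore
$$
|\Lambda^+:\Lambda^+\cap R|\ge p^{2k}.
$$

Put $I=p(\Lambda^+\cap R)$. Both $p\Lambda^+$ and $\{\Lambda,p\Lambda^+\}$ lie
in $\Lambda^+\cap p\widehat\Lambda$. Hence $I$ contains $p^2\Lambda^+$ and
$[\Lambda,p\Lambda^+]$, so it is an ideal satisfying \eqref{ideal}. In the
quotient $\Lambda/I$ of $G$, the Frattini subgroup $p\Lambda^+/I$ is central of
order at least $p^{2k}$. It lies in the subgroup $(\Lambda\cap R)/I$, which has
index $p^k$. This subgroup is elementary abelian, because $px\in I$ and
$[x,y]=p\{x,y\}\in I$ for $x,y\in\Lambda\cap R$. Its preimage in $G$ contradicts
Proposition \ref{frattini}. The induction is complete.

We now know that $\Lambda_3\le p\Lambda$, so we may take $I=p\Lambda$ in
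\eqref{ideal}. Thus $G$ has a quotient of order $p^{\dim\mathfrak q}$ whose
Frattini subgroup is central and elementary abelian. Proposition \ref{frattini}
with $N=\Phi$ gives $\dim\mathfrak q\le\dim V+\frac32\dim V$.
\end{proof}

\section{The structure of $G$: actions by similarities}\label{secsim}

\begin{Proposition}\label{sim}
Let $G$ act without a global fixed point on a metric space $\Omega$, in such a
way that $d(gx,gy)=e^{\chi(g)}d(x,y)$ for a homomorphism $\chi\colon G\to\RR$.
\begin{itemize}
\item[(i)] If $\Omega=\CC$ and $G$ acts by maps $z\mapsto az+b$, then
$\HH^*(\chi(s))=O(1)$.
\item[(ii)] If $\Omega$ is a non-empty complete ultrametric space, then
$\chi=0$.
\end{itemize}
\end{Proposition}

\begin{proof}
We treat both cases together. In case (i), let $v(x,t)$ be the point $(x,e^t)$
of the upper half-space $\mathbb H^3$, and let $\approx$ denote equality up to a
bounded distance. In case (ii), let $v(x,t)$ be the pair formed by the number
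$t$ and the closed ball of radius $e^t$ about $x$. In that case nothing is
rounded: $\approx$ means equality and $\HH^*$ means $\HH$.

In both cases $G$ acts by $gv(x,t)=v(gx,t+\chi(g))$, and $v(x,t)\approx v(y,t)$
if $d(x,y)\le e^t$. Given $o\in\Omega$ and $t'\ge0$, the point $v(x,t)$
determines each of
$$
t,\qquad v(x,t+t'),\qquad\max(t,\log d(o,x)).
$$
Here and below, ``determines'' is meant up to $\approx$, and so at a cost $O(1)$
in entropy. The inequality in (S2) holds for this action and for the translation
action of $G$ on $\RR$ through $\chi$; in case (ii) it follows from (S1).

Put $h=\HH^*(\chi(s))$. In case (ii), Lemma \ref{basic}(iv) gives $h\ge1/\eps$
unless $\chi=0$. It is therefore enough to reach a contradiction when $\eps$ and
$1/h$ are both smaller than a suitable absolute constant.

\medskip
\noindent Step 1: the distribution of $\chi(s)$.

Let $E\subseteq G$ have measure $\pi$. Let $h_E$ and $h'$ be the values of
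$\HH^*(\chi(s))$ conditioned on $s\in E$ and on $s\notin E$. Then
\begin{gather*}
h\le\pi h_E+(1-\pi)h'+\log2,\\
\pi^2h_E+(1-\pi^2)h'\le\HH^*(\chi(s_1s_2))+O(1)\le(1+\eps)h+O(1).
\end{gather*}
Multiplying the first line by $1+\pi$ and using the second, we obtain
\begin{equation}\label{flat}
\pi h_E\ge(\pi-\eps)h-O(1).
\end{equation}
In particular, the set $\{|\chi|<1\}$ has measure at most $q/2$.

\medskip
\noindent Step 2: the choice of a base point.

An element $g$ with $\chi(g)\ne0$ has a unique fixed point $\xi_g$. Let $\nu$ be
the law of $\xi_s$ given $|\chi(s)|\ge1$. By symmetry it is also the law of
$\xi_s$ given $\chi(s)\ge1$. By Lemma \ref{basic}(i), its atoms have mass at
most $1-q/2$. So, after rescaling the metric, independent points $\xi,\xi'$ with
law $\nu$ satisfy
$$
\Pr\bigl(d(\xi,\xi')\ge1\bigr)\ge q/2>\Pr\bigl(d(\xi,\xi')>1\bigr).
$$
Choose $o\in\Omega$ with $\Pr(d(o,\xi)>1)<q/2$. Let $n\ge1$ be the largest real
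number with $\Pr(|\chi(s)|\ge n)\ge q$, and put $\omega=v(o,n)$.

Call $g$ \emph{good} if $1\le|\chi(g)|\le n$ and $d(o,\xi_g)\le1$. The good
elements form a symmetric set of measure at least $1-2q$. They satisfy
\begin{equation}\label{good}
g\omega\approx v(\xi_g,n+\chi(g))\approx v(o,n+\chi(g)).
\end{equation}

Let $\sigma(g)$ record $\rd{\chi(g)}$ and whether $g$ is good, and put
$h_1=\HH^*(s\omega\mid\sigma(s))$. Then $\HH^*(s\omega)=h+h_1+O(1)$, and good
elements contribute only $O(1)$ to $h_1$. We estimate
$\HH^*(s_1s_2\omega\mid\sigma(s_1),\sigma(s_2))$ from below on two disjoint
events.

The event that $s_1$ is good contributes at least $(1-2q)h_1-O(1)$, as we see by
fixing $s_1$. Consider next the event that $s_1$ is not good, $s_2$ is good and
$\chi(s_2)<0$. Here, once $s_2$ is fixed, $s_1s_2\omega$ determines $s_1\omega$
by \eqref{good}. So this event contributes at least $(\frac12-q)h_1-O(1)$. Since
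$s_1s_2\omega$ determines $\chi(s_1)+\chi(s_2)$, it follows that
$$
h+(\tfrac32-3q)h_1-O(1)\le\HH^*(s_1s_2\omega)\le(1+\eps)(h+h_1)+O(1).
$$
Hence $h_1=O(\eps h+1)$. Every word $w$ independent of $s$ therefore satisfies
\begin{equation}\label{upper}
\HH^*(ws\omega)\le h+O(\eps h+1).
\end{equation}

\medskip
\noindent Step 3: a word which violates \eqref{upper}.

Let $a,b,g,s$ be independent with law $\mu$. For $x\in\Omega$, put
$$
\varphi(x)=\HH^*\bigl(\log^+d(o,gx)\bigr),\qquad\text{where }\log^+=\max(0,\log).
$$
If $g$ is good and $\chi(g)>0$, then
$\log^+d(o,gx)\approx\log^+(e^{\chi(g)}d(\xi_g,x))$. So if $d(x,x')\ge1$, the
larger of the two values for $x$ and $x'$ is
$$
\approx\chi(g)+\log\max\bigl(1,d(o,x),d(o,x')\bigr).
$$
By \eqref{flat}, it follows that $\varphi(x)+\varphi(x')\ge h/4$ whenever
$d(x,x')\ge1$. Hence the $\nu$-average of $\varphi$ is at least $qh/16$.

Let $w=(bg)a(bg)^{-1}$. The point $ws\omega$ determines $\chi(a)+\chi(s)$, so
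\begin{equation}\label{lower}
\HH^*(ws\omega)\ge h+\HH^*(ws\omega\mid a,b,s)-O(1).
\end{equation}
Consider the three independent events
$$
\{\chi(a)\ge1\},\qquad\{\chi(b)\ge n,\ d(o,\xi_b)\le1\},\qquad
\{s\text{ good},\ \chi(s)<0\}.
$$
Their probabilities are at least $1/3$, $q/4$ and $1/3$. Fix $a,b,s$ for which
they all hold. By \eqref{good}, $ws\omega\approx v(wo,n+\chi(s)+\chi(a))$, and
this point determines $\max(n+\chi(a),\log d(o,wo))$. The element $w$ has ratio
$e^{\chi(a)}\ge e$ and fixed point $bg\xi_a$. Thus
$$
\log d(o,wo)\approx\chi(a)+\log d(o,bg\xi_a)
=\chi(a)+\chi(b)+\log d(b^{-1}o,g\xi_a).
$$
Since $\chi(b)\ge n$ and $d(b^{-1}o,\xi_b)\le1$, the point $ws\omega$ determines
$$
\log^+d(b^{-1}o,g\xi_a)\approx\log^+d(o,g\xi_a).
$$
Its entropy for these $a,b,s$ is therefore at least $\varphi(\xi_a)-O(1)$. Now
\eqref{lower} gives $\HH^*(ws\omega)\ge(1+q^2/576)h-O(1)$, which contradicts
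\eqref{upper}.
\end{proof}

We combine this with a theorem of Bieri, Neumann and Strebel \cite{BNS}; see
\cite{St} for the following form. Fix the Cayley graph of $G$ for a finite
symmetric generating set, with edges given by right multiplication. Then $G'$ is
finitely generated if and only if, for every non-zero homomorphism
$\chi\colon G\to\RR$, the subgraph spanned by $\{\chi\le0\}$ is connected.

\begin{Proposition}\label{fg}
The group $G'$ is finitely generated.
\end{Proposition}

\begin{proof}
Let $\chi\ne0$, and choose a generator $a$ with $\chi(a)<0$. Let $\Omega$ be the
set of increasing families $(D_t)_{t\in\RR}$ in which $D_t$ is a component of
the subgraph spanned by $\{\chi\le t\}$. The path $1,a,a^2,\dots$ defines one
such family. The distance $\exp\inf\{t\mid D_t=D'_t\}$ makes $\Omega$ a complete
ultrametric space. The rule $(gD)_{t+\chi(g)}=gD_t$ defines an action by
similarities of ratio $e^{\chi(g)}$.

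By Proposition \ref{sim}(ii), some family $(D_t)$ is fixed by $G$. We have
$1\in D_{t_0}$ for some $t_0$, and so $g\in D_{t_0+\chi(g)}$ for all $g$. If
$\chi(g)\le0$, the path $g,ga,ga^2,\dots$ stays in $\{\chi\le0\}$ and eventually
enters $D_0$. So this subgraph is connected.
\end{proof}

\section{The structure of $G$: affine quotients}\label{secaff}

\begin{Proposition}\label{affine}
If $G$ acts on $\RR$ by maps $x\mapsto\lambda(g)x+b(g)$ with $\lambda(g)>0$,
then its image in the affine group is abelian.
\end{Proposition}

\begin{proof}
Suppose not. The group $T=\lambda(G)$ is non-trivial and torsion-free. By
Proposition \ref{fg}, $b(G')$ is a non-zero finitely generated subgroup of
$\RR$, and it is invariant under $T$. Hence $T$ consists of units in the ring of
integers $\mathcal O$ of the number field $F=\QQ(T)$. Put $n=[F:\QQ]$.

Composing $b$ with an $F$-linear map $\RR\to F$ which does not vanish on
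$b(G')$, we may assume that $b$ takes values in $F$. Let $\overline G$ be the
image of $G$ in the affine group of $F$, and let $B\le F$ be its group of
translations. Then $B$ is finitely generated, non-zero and $T$-invariant, so
$B\cong\ZZ^n$. Put $P=\overline G/pB$ and $\overline B=B/pB$. Thus
$P'\le\overline B$ and $P/\overline B\cong T$.

\medskip
\noindent Step 1: $P$ is nilpotent.

Suppose that $\lambda(g_0)\not\equiv1\pmod{\mathfrak p}$ for some $g_0\in G$ and
some prime $\mathfrak p$ of $\mathcal O$ above $p$. Move the origin to the fixed
point of $g_0$, and rescale so that the least $\mathfrak p$-adic valuation of a
value of $b$ is $0$. Reduction modulo $\mathfrak p$ then maps $G$ onto a
non-abelian group of affine maps of $\mathcal O/\mathfrak p$.

Let $N$ be the kernel of $\lambda\bmod\mathfrak p$. It is a proper subgroup of
index prime to $p$, and $b\bmod\mathfrak p$ induces a homomorphism on
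$N/\Phi(N)$. Apply Lemma \ref{basic}(i) to the preimage of the centre of the
reduced group, and then to the preimage of a centralizer. This shows that
$b([s_1,s_2])\not\equiv0$ with probability at least $q^2$. The word
$w=s_0[s_1,s_2]s_0^{-1}$ has $b(w)=\lambda(s_0)b([s_1,s_2])$. Therefore
$\HH(w\Phi(N))\ge q^2c(N)>0$, contrary to Lemma \ref{gain}(ii).

Hence $(t-1)^n\in p\mathcal O$ for all $t\in T$. The characteristic polynomial
of $(t-1)^n$ acting on $F$ is then congruent to $x^n$ modulo $p$. So the abelian
group $T$ acts unipotently on $\overline B$, and $P$ is nilpotent.

\medskip
\noindent Step 2: $P$ has class at most $2$.

We first note a consequence of Proposition \ref{frattini}. Let $P_1$ be a
quotient of $P$ by a normal subgroup contained in $\overline B$, and suppose
that $P_1$ has class at most $2$. Let $N_1$ be an abelian subgroup of index
$p^k$ containing $\Phi(P_1)$. Then
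\begin{equation}\label{count}
|P_1'|\cdot|T:\lambda(N_1)|\le p^{3k/2}.
\end{equation}
Indeed, $\Phi(P_1)$ is central, since $P_1'$ is central and elementary abelian.
As $T$ is torsion-free, $\Phi(N_1)=N_1^p$ meets the image of $\overline B$
trivially, and $|T^p:\lambda(N_1)^p|=|T:\lambda(N_1)|$. So the left side of
\eqref{count} is at most $|\Phi(P_1):\Phi(N_1)|$.

Now suppose that $\gamma_3(P)\ne1$. Factoring out a normal subgroup of $P$ of
index $p$ in $\gamma_3(P)$, we get a group $R$ in which $\gamma_3(R)$ is central
of order $p$. Let $L$ be the centralizer of $R'$, and let $D$ be the
intersection of $R'$ with the centre of $R$. Commutation is a perfect pairing
$$
R/L\times R'/D\to\gamma_3(R).
$$
So both factors are elementary abelian, of the same order $p^k>1$. The three
subgroups lemma gives $L'\le D$, and $L$ contains the image of $\overline B$.
For $P_1=R/D$ and $N_1=L/D$, inequality \eqref{count} reads
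$p^{2k}\le p^{3k/2}$, a contradiction.

\medskip
\noindent Step 3: the subgroup $N=\ker\lambda$ satisfies $c(N)=O(n)$.

Each embedding $\sigma\colon F\to\CC$ gives an action on $\CC$ with non-abelian
image, and hence without a global fixed point. By Proposition \ref{sim}(i), the
$n$ integers $\rd{\log|\sigma\lambda(s)|}$ have joint entropy $O(n)$. If two
values of $\lambda(s)$ give the same integers, then their ratio is an element of
$\mathcal O$ whose conjugates all lie in the disc $|z|\le e$. There are only
$e^{O(n)}$ such elements. Indeed, partition the disc into $O(1)$ sets of
diameter less than $1$. If corresponding conjugates of two elements lie in the
same sets, then their difference has norm less than $1$ in absolute value, and
is zero. Thus $c(N)=\HH(\lambda(s))=O(n)$.

\medskip
\noindent Step 4: some $N$-valued word $u$ with at most $4$ letters satisfies
\begin{equation}\label{visible}
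\HH(b(u)\bmod pB)\ge n/40.
\end{equation}

Suppose first that $\dim P'\ge n/2$. By Step 2, commutation induces an
alternating bilinear map $f\colon V\times V\to P'$. Take $\rho$ and $V_0$ as in
Lemma \ref{slice}. Apply \eqref{count} to $P/f(V_0,V_0)$ and the abelian
subgroup corresponding to $V_0$. We find that $\dim P'\le8\rho+12\rho$, so
$\rho\ge n/40$. By Lemma \ref{basic}(ii), the word $u=[s_1,s_2]$ satisfies
\eqref{visible}.

Otherwise $E=\overline B/P'$ has dimension at least $n/2$. As $T$ is free
abelian, $P/P'\cong T\times E$. Let $L$ be the kernel of the resulting map
$G\to E$. Take $u=a^{-1}a'$, where $a$ and $a'$ are conditionally independent
copies of $s$ given $sN$. By Lemma \ref{basic}(iii),
$$
\HH(uL)\ge\HH(a'L\mid a)=c(N\cap L)-c(N)\ge c(L)-\eps\bigl(c(L)+c(N)\bigr).
$$
Now \eqref{visible} follows from Lemma \ref{basic}(ii) and Step 3.

\medskip
\noindent Step 5: conclusion.

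Take $s_0$ independent of $u$ and put $w=[s_0,u]$, so that
$b(w)=(\lambda(s_0)-1)b(u)$. The map $b$ induces a linear map $N_\QQ\to F$. By
Lemma \ref{gain}(ii) and Step 3, there is a $\QQ$-subspace $U\le F$ with
$$
\dim U+\HH(b(w)\bmod U)=O(\eps n).
$$
By Lemma \ref{basic}(i), $\lambda(s_0)\ne1$ with probability at least $q$. Fix a
suitable such value, and put $U_1=(\lambda(s_0)-1)^{-1}U$. Then
$\HH(b(u)\bmod U_1)=O(\eps n)$. The elements of $B$ in one coset of $U_1$ lie in
at most $p^{\dim U}$ classes modulo $pB$. Hence
$\HH(b(u)\bmod pB)=O(\eps n)$, which contradicts \eqref{visible}.
\end{proof}

\section{The ordered case: proof of Theorem \ref{rigid}}\label{secord}

Recall that a subgroup $D$ of an ordered group is \emph{convex} if
$1\le x\le y\in D$ implies $x\in D$. The convex subgroups form a chain, which is
closed under unions.

\begin{Lemma}\label{convex}
Let $G$ be an ordered group such that $G$ and $G'$ are finitely generated. Let
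$M\ne1$ be a normal subgroup with $G/M$ torsion-free nilpotent. Then $M$ has a
largest proper convex subgroup.
\end{Lemma}

\begin{proof}
Suppose not. Then the chain $\mathcal C$ of proper convex subgroups of $M$ has
union $M$. The group $G$ acts on $\mathcal C$ by $g\cdot D=gDg^{-1}$, and this
action preserves inclusion. We say that a statement holds for \emph{large} $D$
if it holds whenever $D$ contains a certain finite subset of $M$.

Choose normal subgroups $M=G_0<G_1<\dots<G_n=G$ such that $G_i/G_{i-1}$ is
infinite cyclic and central in $G/G_{i-1}$, and such that $G'M$ has finite index
in some $G_l$. Write $G_i=G_{i-1}\langle z_i\rangle$. Let $\mathcal C_i$ be the
set of members of $\mathcal C$ fixed by $z_1,\dots,z_i$.

The group $G_l$ is finitely generated, because $G'$ and $G_l/G'$ are, and
$G_l/M$ is finitely presented. So there is a finite subset of $M$ which
generates $G_l$ together with $z_1,\dots,z_l$, and whose normal closure in $G_l$
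is $M$. A member of $\mathcal C_l$ containing this set would be normal in $G_l$,
and so equal to $M$. Hence $\bigcup\mathcal C_l\ne M$. Choose $1\le i\le l$ with
$\bigcup\mathcal C_{i-1}=M$ and $\bigcup\mathcal C_i\ne M$, and put $z=z_i$.

Each element of $G_{i-1}$ fixes all large members of $\mathcal C_{i-1}$. As
$G_{i-1}$ is normal, each element of $G$ sends large members of
$\mathcal C_{i-1}$ into $\mathcal C_{i-1}$. Take a large $D\in\mathcal C_{i-1}$
which is not contained in $\bigcup\mathcal C_i$. Then $z\cdot D\ne D$. Replacing
$z$ by $z^{-1}$ if necessary, we get a strictly increasing sequence
$D_j=z^j\cdot D$, $j\ge0$, in $\mathcal C_{i-1}$. Its union is convex, contains
$D$ and is fixed by $z_1,\dots,z_i$. So this union is $M$.

Let $g\in G$. Since $g$ and $z$ commute modulo $G_{i-1}$, we have
$g\cdot D_{j+1}=zg\cdot D_j$ for all large $j$. Hence there is an integer
$\ell(g)$ such that
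$$
D_{j+\ell(g)}\le g\cdot D_j<D_{j+\ell(g)+1}\qquad\text{for all large }j.
$$
The function $\ell$ is constant on cosets of $M$, and satisfies
$$
\ell(gg')-\ell(g)-\ell(g')\in\{0,1\},\qquad\ell(z^k)=k.
$$
In particular, it is bounded on commutators. In a finitely generated nilpotent
group, every element of the derived subgroup is a product of boundedly many
commutators. So $\ell$ is bounded on $G'M$. This is impossible, because $G'M$
contains a positive power of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Proposition \ref{nil}, $G$ has a torsion-free nilpotent quotient $Q=G/M$ of
greatest Hirsch length, and it suffices to prove that $M=1$. Suppose that
$M\ne1$. By Proposition \ref{fg} and Lemma \ref{convex}, $M$ has a largest
proper convex subgroup $D$, which is then normal in $G$. By H\"older's theorem,
$M/D$ is an ordered subgroup of $\RR$, and its order-preserving automorphisms
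are multiplications by positive real numbers (see \cite{Gl}). Thus conjugation
defines a homomorphism $\lambda\colon Q\to\RR_{>0}$.

If $\lambda$ is trivial, then $G/D$ is torsion-free nilpotent, contrary to the
choice of $Q$.

If $\lambda$ is non-trivial, let $\RR_\lambda$ be the corresponding $Q$-module.
All the groups $H^j(Q,\RR_\lambda)$ vanish. This standard fact follows by
induction on the Hirsch length, from the spectral sequence of an infinite cyclic
central subgroup with torsion-free quotient. Indeed, the cohomology of that
subgroup is zero if it acts non-trivially, and otherwise it is $\RR_\lambda$ in
degrees $0$ and $1$.

In particular, the extension of $Q$ by $\RR_\lambda$ induced from $G/D$ splits.
So $G$ acts on $\RR$ by affine maps with linear part $\lambda$, and $M/D$ acts
faithfully by translations. The image contains a non-trivial translation and a
non-trivial dilation, so it is not abelian. This contradicts Proposition
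\ref{affine}.
\end{proof}

\section{Polynomial bounds: proofs of Theorems \ref{main} and \ref{approx}}
\label{secfinal}

\begin{proof}[Proof of Theorem \ref{approx}]
Apply Theorem \ref{exist} to $A$, with the constant $\eps$ of Theorem
\ref{rigid}. The resulting group $G$ is nilpotent, and it is generated by
$A_0=A^2\cap G$. For $n\ge2$, the set $A^n$ is covered by $K^{n-1}$ left
translates of $A$. Each of them meets $G$ in at most $|A_0|$ elements, so
$|A^n\cap G|\le K^{n-1}|A_0|$.

In an ordered group the map $x\mapsto x^p$ is injective. Hence
$|A^{2p}\cap\Phi(G)|\ge|A_0|$. If $A_0$ meets exactly $R$ cosets of $\Phi(G)$,
it follows that
$$
R\,|A_0|\le|A^{2p+2}\cap G|\le K^{2p+1}|A_0|.
$$
Thus $c(\Phi(G))\le\log R=O(\log K)$, and Lemma \ref{basic}(ii) gives
$\log|G:\Phi(G)|=O(\log K)$. So $G$ has Hirsch length $O(\log K)$, and
$r_G(G)=O(\log K)$.

The inequality in Theorem \ref{exist} now yields $|A_0|\ge K^{-O(1)}|A|$. Each
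left coset of $G$ which meets $A$ contains at least $|A_0|$ elements of $A^3$.
As $|A^3|\le K^2|A|$, there are at most $K^{O(1)}$ such cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By a theorem of Tao \cite[Theorem 4.6]{Ta}, if $K\ge2$ and $|S^2|\le K|S|$, then
$S$ is covered by $K^{O(1)}$ left translates of a $K^{O(1)}$-approximate group.
Apply Theorem \ref{approx} to this approximate group.
\end{proof}

Finally, we check that Theorem \ref{main} is sharp. Let $X$ be a basis of a free
group of rank $2^d$, where $d\ge1$. The subset
$$
S=\{1,\dots,m\}^d\times X
$$
of the orderable group $\ZZ^d\times\langle X\rangle$ satisfies \eqref{doubling}
with $K=4^d$. A nilpotent subgroup has cyclic image in $\langle X\rangle$, and a
coset of a cyclic subgroup contains at most two elements of $X$. So at least
$\sqrt K/2$ cosets are needed. If $K^C$ cosets suffice and $m$ is large, then
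the subgroup meets $\ZZ^d$ in a group of rank $d=\frac12\log_2K$.

The class of the subgroup cannot be bounded independently of $K$ either. The
balls in a finitely generated torsion-free nilpotent group have bounded
doubling. If a ball of radius $R$ is covered by fewer than $R$ cosets of a
subgroup, then that subgroup has finite index, and so it has the same class as
the whole group.

\end{document}
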